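\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\CP{{\mathbb{CP}}}
\def\Mod{\operatorname{Mod}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{On the recognition of the braid monodromy of a plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The braid monodromy of a cuspidal plane curve of degree $d$ is a factorization of the full twist of $B_d$, defined up to Hurwitz moves and conjugation. We prove that, for a suitable fixed $d$, no algorithm decides whether two such factorizations are equivalent, and no algorithm decides whether a given one comes from an algebraic curve. The isotopy problem for symplectic cuspidal curves in $\CP^2$ is unsolvable as well. Finally, we show that the isomorphism problem for Lefschetz fibrations over the sphere is unsolvable in every genus $g\geqslant 12$. The constructions rest on the structure of the centralizers of periodic and reducible braids.
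\end{abstract}

\section{Introduction and statement of the results}

In 1981, Moishezon \cite{Mo1} began a programme to classify plane curves, and through them algebraic surfaces, by computing in braid groups. A curve of degree $d$ is encoded by a factorization of the full twist $\Delta^2\in B_d$. Auroux and Katzarkov \cite{AK} later extended this encoding to symplectic $4$-manifolds. To use it, one has to answer two questions: when are two factorizations equivalent, and which factorizations come from algebraic curves? Moishezon \cite{Mo2} showed that not all of them do. Both questions are discussed in Auroux's survey \cite{Au1}, and in \cite{Au2} he asks whether the analogue of the first one for mapping class groups is decidable.

The algorithmic theory of braids gives some grounds for optimism. The conjugacy problem is solvable for braids \cite{Ga} and for tuples of braids \cite{LL}. Centralizers are computable \cite{Mak}, and Gonz\'alez-Meneses and Wiest \cite{GW} determined their structure. In this paper we use that structure to show that neither of the two questions has an algorithmic answer.

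A \emph{factorization} of an element of a group is a finite sequence $F=(t_1,\ldots,t_r)$ whose product is that element. Two factorizations are \emph{Hurwitz equivalent}, written $F\sim F'$, if they are related by the moves
\begin{equation}\label{E:move}
(\ldots,t_i,t_{i+1},\ldots)\longmapsto(\ldots,t_it_{i+1}t_i^{-1},t_i,\ldots)
\end{equation}
and their inverses. They have the \emph{same type} if they are Hurwitz equivalent after a simultaneous conjugation of all the factors of one of them. We call a factorization in $B_d$ \emph{cuspidal} if each factor is conjugate to $\sigma_1$ (a \emph{half twist}) or to $\sigma_1^3$ (a \emph{cusp}). It is customary to allow conjugates of $\sigma_1^2$ too, but we shall not need them.

Every cuspidal factorization $H$ of $\Delta^2\in B_d$ is the braid monodromy of a symplectic curve $C(H)\subset\CP^2$ of degree $d$ whose singularities are ordinary cusps. Factorizations of the same type give symplectically isotopic curves \cite{Mo2,KK}. We write $\pi(H)$ for the fundamental group of the complement of $C(H)$.

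We fix once and for all two disjoint recursively enumerable sets $I,J\subset\N$ which are \emph{recursively inseparable}: no recursive set contains $J$ and misses $I$. Our main result is:

\begin{theorem}\label{T:main}
There exist an integer $d$, two cuspidal factorizations $H_I,H_J$ of $\Delta^2\in B_d$, and a computable sequence $(H_n)_{n\in\N}$ of cuspidal factorizations of $\Delta^2\in B_d$, all with $d^2/6$ cusps, such that:
\begin{enumerate}
\item $H_n\sim H_I$ if $n\in I$, and $H_n\sim H_J$ if $n\in J$.
\item $H_J$ is the braid monodromy of an algebraic curve $C_0$, and $\pi(H_J)$ is cyclic.
\item $\pi(H_I)$ has an infinite simple quotient.
\end{enumerate}
\end{theorem}

\begin{cor}\label{C:main}
For this value of $d$, none of the following questions about a cuspidal factorization $H$ of $\Delta^2\in B_d$ can be decided by an algorithm:
\begin{enumerate}
\item Is $H$ Hurwitz equivalent to $H_J$? Does it have the same type as $H_J$?
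\item Is $C(H)$ isotopic to $C_0$? Here the isotopy may be understood in the symplectic, the smooth or the topological sense.
\item Is $H$ the braid monodromy of some algebraic curve?
\end{enumerate}
\end{cor}

The method also applies to the mapping class group of a closed surface $\Sigma$ of genus $g\geqslant2$. A factorization $F$ of $1\in\Mod(\Sigma)$ into right-handed Dehn twists defines a Lefschetz fibration $X(F)\to S^2$. Two such fibrations are isomorphic exactly when the factorizations have the same type, and the $4$-manifold $X(F)$ is symplectic (see \cite{GS}). The next theorem answers the question of \cite{Au2}.

\begin{theorem}\label{T:lefschetz}
For every $g\geqslant12$ there exist factorizations $F_I,F_J$, and a computable sequence of factorizations $(F_n)_{n\in\N}$, of $1\in\Mod(\Sigma)$ into a fixed number of right-handed nonseparating Dehn twists, such that:
\begin{enumerate}
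\item $F_n\sim F_I$ if $n\in I$, and $F_n\sim F_J$ if $n\in J$.
\item $X(F_J)$ is simply connected, and $\pi_1(X(F_I))$ has an infinite simple quotient.
\end{enumerate}
Hence no algorithm decides whether a Lefschetz fibration of genus $g$ over $S^2$ is isomorphic to $X(F_J)$, or whether its total space is diffeomorphic to $X(F_J)$.
\end{theorem}

This can be read as a version for symplectic $4$-manifolds of Markov's theorem \cite{Mar}, whose unrecognizable manifolds are connected sums of copies of $S^2\times S^2$.

The closest earlier result is due to Liberman and Teicher \cite{LT}, who proved that Hurwitz equivalence is undecidable for tuples of \emph{arbitrary} braids. Their theorem does not cover the factorizations that arise from curves, where both the product and the conjugacy classes of the factors are prescribed. Like them, we use Mihailova's subgroups of a product of two free groups \cite{Mih}. (For recent work on the membership problem in mapping class groups, see Kazachkov \cite{Kaz}.) Our task is to place such a subgroup inside the monodromy group of a curve without making the group of the complement collapse, and to arrange that one of the outcomes is algebraic.

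Several other ingredients have precedents. Conjugating part of a factorization is the operation behind the non-isotopic curves of \cite{Mo2,ADK}, and behind Lefschetz fibrations with prescribed fundamental group \cite{ABKP,Ko}. The coverings of section~\ref{S:per} are a variant of those of Oka \cite{Oka}. The argument of section~\ref{S:full} follows the pattern of the stable classification theorems in \cite{KK,Au3}.

We have not computed $d$. Moreover, the cusps are essential to our construction, so we obtain nothing about the isotopy problem for smooth symplectic curves.

The paper is organized in the following way. Section~\ref{S:pre} collects standard facts. In section~\ref{S:per} we use centralizers of periodic braids to lift factorizations, and we construct two curves of degree $24$. In section~\ref{S:red} we use the centralizer of a reducible braid to encode a word problem. Section~\ref{S:full} compares factorizations whose factors generate the whole braid group. Theorem~\ref{T:main} and its corollary are proved in section~\ref{S:proof}, and theorem~\ref{T:lefschetz} in section~\ref{S:lef}.


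\section{Prerequisites on factorizations}\label{S:pre}

If $F=(t_1,\ldots,t_r)$ is a factorization, its \emph{monodromy group} $\gen F$ is the group generated by the $t_i$. Hurwitz moves do not change it. We write $F^h=(h^{-1}t_1h,\ldots,h^{-1}t_rh)$. Concatenation is denoted $F\cdot F'$, and $F^{(s)}$ is the concatenation of $s$ copies of $F$. The moves \eqref{E:move} define a right action of $B_r$ on $r$-tuples, which commutes with simultaneous conjugation. The full twist acts as conjugation by $t_1\cdots t_r$, so every factorization is Hurwitz equivalent to its conjugate by its own product. The following lemma is well known (see \cite{KK,Au3}).

\begin{lemma}\label{L:central}
Let $F$ be a factorization of a central element, and let $X$ be any factorization. Then:
\begin{enumerate}
\item $F\cdot X\sim X\cdot F$.
\item $F^h\cdot X\sim F\cdot X$ for every $h\in\gen X$.
\item $F$ is Hurwitz equivalent to its cyclic permutations, and to $F^h$ for every $h\in\gen F$.
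\end{enumerate}
\end{lemma}

\begin{proof}
If $W$ is a factorization with product $w$, we can move a factor $t$ across $W$ in two ways:
$$
W\cdot(w^{-1}tw)\;\sim\;(t)\cdot W\;\sim\;W^{t^{-1}}\cdot(t).
$$
Taking $W=F$ gives (1). It also gives (2) when $h^{-1}$ is a factor of $X$. Since this applies to all conjugates of $F$, (2) follows. If $F=(t)\cdot W$, then $w$ commutes with $t$. Hence $F\sim W\cdot(t)$ and $F\sim (W\cdot(t))^{t^{-1}}\sim F^{t^{-1}}$. After a cyclic permutation, any factor can play the part of $t$. This proves (3), because the elements $h$ with $F^h\sim F$ form a group.
\end{proof}

We regard $B_k$ as the mapping class group of a disk $D$ centered at $0$, with punctures $P_1,\ldots,P_k$ evenly spaced on a smaller concentric circle. Let $\ell$ be a radius passing between $P_k$ and $P_1$, and take its outer end as base point. Let $x_i$ be the loop which follows $\ell$ to the centre, goes out radially to $P_i$, encircles it and comes back. A homomorphism $\rho$ from the fundamental group of the punctured disk to a group $G$ is identified with the tuple $(\rho(x_1),\ldots,\rho(x_k))$. We choose the orientation conventions so that $\sigma_i$ acts on these tuples by \eqref{E:move}. The braid $\delta_k=\sigma_1\cdots\sigma_{k-1}$ rotates the punctures by one step, and $\delta_k^k=\Delta^2$. The half twist along the chord $P_iP_{i+2}$ is
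\begin{equation}\label{E:tau}
\tau_i=\sigma_i\sigma_{i+1}\sigma_i^{-1}=\sigma_{i+1}^{-1}\sigma_i\sigma_{i+1}.
\end{equation}

Let $t$ be the half twist along an arc, and let $u,v$ be the meridians of its two ends, joined along the arc. From \eqref{E:move} one gets
\begin{equation}\label{E:fix}
t\mbox{ fixes }\rho\iff\rho(u)=\rho(v),\qquad\quad t^3\mbox{ fixes }\rho\iff\rho(uvu)=\rho(vuv).
\end{equation}
By the Zariski--van Kampen theorem, the homomorphisms $\pi(H)\to G$ correspond to the tuples in $G^d$ which have product $1$ and are fixed by every factor of $H$. In particular, $\pi(H)$ is cyclic if $\gen H=B_d$.

Suppose that a braid is supported in a subdisk with $e$ punctures, where it equals $h^{-1}\delta_eh$. Its \emph{splitting} is the factorization $(\sigma_1,\ldots,\sigma_{e-1})^h$, whose factors generate the braid group of the subdisk. The centralizer of $\delta_e$ is generated by $\delta_e$ (\cite{BDM}, \cite[section 3]{GW}), so the splitting is well defined up to Hurwitz equivalence.

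\begin{definition}
A \emph{$(k,N)$-curve} is a curve $C\subset\C^2$ with an equation
$$
y^k+p_1(x)y^{k-1}+\cdots+p_k(x)=0,\qquad \deg p_j\leqslant jN,
$$
satisfying two conditions. First, its only singularities are ordinary cusps with non-vertical tangent. Second, if $c_j$ is the coefficient of $x^{jN}$ in $p_j$, then the roots $\lambda_1,\ldots,\lambda_k$ of $\lambda^k+c_1\lambda^{k-1}+\cdots+c_k$ are distinct.
\end{definition}

For large $|x|$ the $k$ branches of $C$ have the form $y=\lambda_jx^N+O(x^{N-1})$. So if we follow the $k$ roots along a geometric basis of loops around the critical values of the projection $x\colon C\to\C$, we obtain a factorization of $\Delta^{2N}\in B_k$. Each of its factors is a product of braids supported in disjoint subdisks, one for each critical point in the fibre. A cusp contributes the cube of a half twist. A smooth point where the projection has local degree $e$ contributes a braid $\delta_e$, which we replace by its splitting. The result is a cuspidal factorization of $\Delta^{2N}$, whose type depends only on $C$. The factorizations of this type will be called \emph{algebraic}.

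When $N=1$, the closure of $C$ is a cuspidal curve of degree $k$ in $\CP^2$, transverse to the line at infinity. Replacing $x$ by $x+\epsilon y$ makes the projection generic. This separates the critical points which lie in one fibre, and it turns a point of local degree $e$ into $e-1$ simple tangencies whose monodromy is the splitting of $\delta_e$. So the algebraic factorizations of $\Delta^2$ are the braid monodromies, in the usual sense, of cuspidal algebraic curves.

\begin{lemma}\label{L:power}
If $E$ is algebraic, so is $E^{(s)}$ for every $s\geqslant1$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ is a regular value, and use it as base point. Substituting $x^s$ for $x$ turns a $(k,N)$-curve into a $(k,sN)$-curve. A geometric basis of loops lifts to $s$ consecutive copies of itself, one in each of $s$ sectors.
\end{proof}


\section{Periodic braids and coverings}\label{S:per}

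\subsection{Lifting a factorization}

Let $B_k(D^*)$ be the braid group of $D^*=D\setminus\{0\}$, that is, the group obtained by marking the centre as an extra fixed point. We embed $B_k$ in it as the group of braids supported away from $\ell$. Forgetting the centre gives a retraction $\varphi\colon B_k(D^*)\to B_k$. Let $\Omega\in B_k(D^*)$ be the Dehn twist along $\partial D$.

A \emph{node} is the full twist along an arc joining the centre to a puncture. Nodes lie in the kernel of $\varphi$. A node is \emph{simple} if its arc meets $\ell$ only at the centre. The radial nodes are simple, and all simple nodes are conjugate under $B_k$.

The branched covering $\theta_m(re^{it})=re^{imt}$ gives a homomorphism $\theta_m^*\colon B_k(D^*)\to B_{mk}$, by lifting. For $m\geqslant2$ it is an isomorphism onto the centralizer of the periodic braid $\theta_m^*(\Omega)=\delta_{mk}^k$ (\cite{BDM}, \cite[section 3]{GW}). In particular,
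$$
\theta_m^*(\Omega^m)=\Delta^2 .
$$
A half twist lifts to a product of $m$ half twists along disjoint arcs, and a cusp lifts to a product of $m$ commuting cusps. The arc of a node lifts to a star with $m$ rays, and the node lifts to the braid $\delta_m$ in a neighbourhood of this star.

Let $X$ be a factorization in $B_k(D^*)$ into half twists, cusps and nodes. We define a cuspidal factorization $\Theta_m(X)$ in $B_{mk}$ as follows: each half twist or cusp is replaced by its $m$ lifts, and each node by the splitting of its lift.

\begin{lemma}\label{L:lift}
The factorization $\Theta_m(X)$ has the following properties:
\begin{enumerate}
\item If $X\sim X'$, then $\Theta_m(X)\sim\Theta_m(X')$.
\item If $\rho=(g_1,\ldots,g_k)$ is fixed by $\varphi(t)$ for every factor $t$ of $X$, then the tuple obtained by repeating $(g_1,\ldots,g_k)$ $m$ times is fixed by every factor of $\Theta_m(X)$.
\item If $X=F\cdot T$, where $F$ is cuspidal with $\gen F=B_k$ and $T$ contains a simple node, then $\gen{\Theta_m(X)}=B_{mk}$.
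\end{enumerate}
\end{lemma}

\begin{proof}
(1) Up to Hurwitz equivalence, the block which replaces $sts^{-1}$ is obtained from the block which replaces $t$ by conjugating with $\theta_m^*(s)$. So a Hurwitz move in $X$ amounts to moving one block across the next.

(2) The repeated tuple is $\rho\circ(\theta_m)_*$, since the loops $x_i$ upstairs project to the loops $x_i$ downstairs. A lifted arc projects homeomorphically, so the meridians of its ends project, up to a common conjugation, to those of the original arc. A neighbourhood of a star projects to a disk with just one puncture, so all the meridians in it have the same image. In both cases \eqref{E:fix} gives the claim.

(3) The preimage of $\ell$ cuts the disk into $m$ sectors. The lifts of the factors of $F$ to one sector generate the braid group of that sector. So $\gen{\Theta_m(X)}$ contains every $\sigma_i$ with $k\nmid i$, and hence it contains $\theta_m^*(B_k)$. It also contains the braid group of the star of a simple node. After conjugating by an element of $\theta_m^*(B_k)$, we may take this node to be the radial one ending at $P_1$. We thus obtain the half twist along the chord from $P_{(j-1)k+1}$ to $P_{jk+1}$, for $1\leqslant j<m$. It is conjugate to $\sigma_{jk}$ by a braid of the $j$th sector.
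\end{proof}

This operation can be carried out on algebraic curves:

\begin{prop}\label{P:cover}
Let $E$ be an algebraic factorization of $\Delta^{2m}\in B_k$ with $\gen E=B_k$. There is a sequence $T$ of nodes such that $E\cdot T$ has product $\Omega^m$, and such that $\Theta_m(E\cdot T)$ is an algebraic factorization of $\Delta^2\in B_{mk}$ with monodromy group $B_{mk}$.
\end{prop}

\begin{proof}
Let $C=\{P(x,y)=0\}$ be a $(k,m)$-curve with monodromy $E$. Adding a multiple of $x^m$ to $y$ does not change the monodromy, so we may assume that all the $\lambda_j$ are nonzero. Choose $r$ so large that the critical values lie in $|x|<r$, and that all branches of $C$ have nonzero derivative for $|x|\geqslant r$.

Let $(x_0,c)$ be a point of $C\cap\{|x|\leqslant r\}$ where $|y|$ is maximal. By the maximum principle $|x_0|=r$, and all the roots lie in the disk $|y|<|c|$ as long as $|x|<r$. The line $y=c$ therefore meets $C$ only over $|x|\geqslant r$, and it does so transversally.

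We take $c$ as the centre of each fibre, and the outward ray from $c$ as $\ell$. Then the monodromy of $C\cup\{y=c\}$ takes values in $B_k(D^*)$. Choose a base point in $|x|<r$ close to $x_0$. The loops around the critical values of $C$ can be drawn inside $|x|<r$, and they contribute the factorization $E$ in $B_k$. We complete them to a geometric basis with loops around the points where $C$ meets the line, one of these being a small loop around $x_0$. They contribute a sequence $T$ of nodes. The arc of the node at $x_0$ lies in $|y|<|c|$, apart from its endpoint $c$, so this node is simple. The total product is $\Omega^m$, since $0,\lambda_1,\ldots,\lambda_k$ are distinct.

Now let $C'=\{P(x,u^m+c)=0\}$. Away from $u=0$ it is locally isomorphic to $C$, compatibly with the projections. At the points with $u=0$ it is smooth, by transversality, and the projection has local degree $m$. Its branches at infinity are $u\approx\mu x$, where $\mu$ runs over the $mk$ distinct $m$th roots of the $\lambda_j$. So $C'$ is an $(mk,1)$-curve, and by construction its monodromy is $\Theta_m(E\cdot T)$. The last assertion is lemma~\ref{L:lift}(3).
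\end{proof}

\subsection{Two curves of degree 24}

We now construct two factorizations of $\Delta^2\in B_{24}$ with the same number of cusps. The first has a small monodromy group, and the second has the largest possible one.

\begin{prop}\label{P:F0}
There is a cuspidal factorization $F_\circ$ of $\Delta^2\in B_{24}$, with $96$ cusps, such that:
\begin{enumerate}
\item $\gen{F_\circ}$ contains $\delta_{24}^{6}$ and $\tau_1,\ldots,\tau_{22}$.
\item If $a,b$ are elements of a group and $aba=bab$, then every factor of $F_\circ$ fixes the tuple $(a,b,a,b,\ldots,a,b)$.
\end{enumerate}
\end{prop}

\begin{proof}
In $B_2(D^*)$ one has $\Omega=\sigma_1^2\xi\xi'$, where $\xi,\xi'$ are the two radial nodes in the appropriate order. Since $\Omega$ is central,
$$
X=(\sigma_1^3,\sigma_1^3,\xi,\xi',\xi,\xi',\xi,\xi')
$$
is a factorization of $\Omega^3$. Thus $\Theta_{12}(X)$ is a factorization of $\delta_{24}^6$ with $24$ cusps. Put $F_\circ=\Theta_{12}(X)^{(4)}$. The stars of the two nodes join respectively all the odd and all the even punctures, so each $\tau_i$ lies in the braid group of one of them. Property (2) follows from \eqref{E:fix} and lemma~\ref{L:lift}(2).
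\end{proof}

\begin{prop}\label{P:E0}
There is an algebraic factorization $E_\circ$ of $\Delta^2\in B_{24}$, with $96$ cusps, such that $\gen{E_\circ}=B_{24}$.
\end{prop}

\begin{proof}
It suffices to find a $(3,4)$-curve with six cusps whose monodromy $E$ satisfies $\gen E=B_3$. Indeed, $E^{(2)}$ is then an algebraic factorization of $\Delta^{16}\in B_3$ with $12$ cusps, and we can apply proposition~\ref{P:cover} with $m=8$.

We start from $P_0=(y-e_1)(y-e_2)(y-e_3)$, where
$$
e_1=-(x^2+2x-1)^2,\qquad e_2=0,\qquad e_3=(x^2-2x-1)^2 .
$$
Notice that $e_3-e_1=2(x^2+1)^2$. So there are six critical values, two for each pair of indices, and at each of them exactly one difference $e_i-e_j$ vanishes, to order two. The leading coefficients $-1,0,1$ are distinct. We shall perturb $P_0$ to $P_0+q$, where $q=q_1(x)y^2+q_2(x)y+q_3(x)$ is small and $\deg q_j\leqslant4j$.

Near the singular point over a critical value $x_p$, two applications of the Weierstrass preparation theorem give
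$$
P_0+q=\mbox{unit}\cdot\big((y-\mu_p(x))^2-f_p(x)\big),\qquad
f_p=\mbox{unit}\cdot(v^4+c_{p,2}v^2+c_{p,1}v+c_{p,0}).
$$
Here $v$ is a translate of $x$, and everything depends holomorphically on $q$. For $q=0$, the function $\mu_p$ is the mean of the two colliding roots, and all the $c_{p,i}$ vanish. Differentiating at $q=0$ and setting $y=\mu_p(x)$, we see that the variation of $c_{p,2}v^2+c_{p,1}v+c_{p,0}$ in the direction $q$ is a fixed unit times $q(x,\mu_p(x))$, modulo $(x-x_p)^3$.

We claim that these six $2$-jets of $q(x,\mu_p(x))$ can be prescribed at will. Polynomials $q_3(x)$ of degree at most $11$ realize any six $1$-jets. Next, suppose that $e_i$ and $e_l$ collide at $x_p$, and let $j$ be the third index. Take $q=s(x)(y-e_i)(y-e_j)$, where $s$ is a cubic vanishing at the three other critical values which involve $e_l$. The corresponding function vanishes to order exactly two at $x_p$, and to order at least three at the other five critical values. This proves the claim.

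Hence $q\mapsto(c_{p,i})\in\C^{18}$ is a submersion at $0$. We can therefore choose a small $q$ for which all six quartics equal $(v-\epsilon)^3(v+3\epsilon)$, with $\epsilon\neq0$. Each singular point of $P_0=0$ is replaced by one ordinary cusp and one simple tangency, and we get a $(3,4)$-curve with six cusps.

Finally, for $1-\sqrt2<x<\sqrt2-1$ the roots $e_1<e_2<e_3$ are real. The first two collide at one end of this interval, and the last two at the other end. So the two simple tangencies which appear near the ends have monodromies $\sigma_1$ and $\sigma_2$.
\end{proof}


\section{Reducible braids and the word problem}\label{S:red}

\subsection{An auxiliary group}

The next lemma is a variant of a construction of Miller \cite{Mil}.

\begin{lemma}\label{L:G}
There is a finitely presented group $G=\gen{a,b\mid r_1,\ldots,r_q}$ such that:
\begin{enumerate}
\item $aba=bab$ and $(ab)^3=1$ in $G$.
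\item $G$ is perfect and has an infinite simple quotient $Q$.
\item For every $p\in G$ there is a computable sequence of words $p_n$ which represent $1$ if $n\in I$, and $p$ if $n\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the abelian group with generators $e,e_0,e_1,\ldots$ and relations $e_n=1$ for $n\in I$ and $e_n=e$ for $n\in J$. It is recursively presented, and $e$ has infinite order. By Higman's theorem \cite{Hi}, preceded by the usual explicit embedding into a two-generator group, it embeds in a finitely presented group $L$ in such a way that a word for $e_n$ can be computed from $n$.

By a theorem of Schupp \cite{Sch}, every countable group embeds in a simple quotient of $\Z/2*\Z/3=\gen{a,b\mid aba=bab,\ (ab)^3=1}$. Let $Q$ be such a quotient containing $L$, and write the generators of $L$ as words in $a,b$. We define $G$ by the following finitely many relations, chosen so that they hold in $Q$: those in (1); the defining relations of $L$; an expression of each of $a,b$ as a product of commutators; and an expression of each of $a,b$ as a product of conjugates of $e^{\pm1}$.

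Then (1) and (2) hold. Every $p\in G$ is a product of conjugates of $e^{\pm1}$, and we obtain $p_n$ by replacing $e$ with $e_n$ in this product.
\end{proof}

Let $\Phi$ be the free group on $a,b$. We denote by $\bar u$ the image in $G$ of $u\in\Phi$, and by $\Lambda$ the kernel of $\Phi\to G$.

\subsection{Conjugating a factorization}

The following proposition is the common core of our two theorems. Its first step is the classical commutator trick for displaced subgroups (see for instance \cite{BIP}).

\begin{prop}\label{P:core}
Let $W$ be a factorization of a central element of a group $\Gamma$, and let $K$ be a subgroup of $\Gamma$. Suppose that:
\begin{enumerate}
\item there is $R\in\gen W$ such that $K$ commutes elementwise with $RKR^{-1}$;
\item there is a homomorphism $z\colon\Phi\times\Phi\to\Gamma$ such that $z(u,v)\in K$ whenever $\bar u=\bar v$.
\end{enumerate}
Then there exist a finite set $Y_0\subset K$ containing $1$, a computable sequence $z_n\in\Gamma$, and an element $z_*=z(1,v_*)$ with $\bar v_*=aba$, with the following property. If $Y$ is a finite set with $Y_0\subset Y\subset K$, and $F$ is the concatenation of the $W^y$ for $y\in Y$, then
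$$
F^{z_n}\sim F\quad\mbox{for }n\in I,\qquad\qquad F^{z_n}\sim F^{z_*}\quad\mbox{for }n\in J.
$$
\end{prop}

\begin{proof}
Let $M$ be the group generated by the elements $y^{-1}Ry$ with $y\in K$. It is normalized by $K$. For $\alpha,\beta\in K$, the element $\alpha'=R\alpha^{-1}R^{-1}$ commutes with $\beta$, and $\alpha\alpha'\in M$. Hence $[\alpha,\beta]=[\alpha\alpha',\beta]\in M$. This shows that $[K,K]\subset M$.

Since $G$ is perfect, there is an endomorphism $\varepsilon$ of $\Phi$, with image in $[\Phi,\Phi]$, which induces the identity of $G$. Put $z'(u,v)=z(\varepsilon(u),\varepsilon(v))$. Then $z'$ also satisfies (2). For $c\in\{a,b\}$ and $1\leqslant j\leqslant q$, the elements
$$
z'(c,c)\qquad\mbox{and}\qquad z'(1,[r_j,c])=[z'(1,r_j),z'(c,c)]
$$
belong to $[K,K]$, and hence to $M$. There are finitely many of them, so they lie in the group generated by the $y^{-1}Ry$ for $y$ in some finite set $Y_0\ni1$. They therefore lie in $\gen F$ whenever $Y\supset Y_0$. The group $[\Lambda,\Phi]$ is the normal closure in $\Phi$ of the $[r_j,c]$, and conjugation by $(u,u)$ sends $(1,w)$ to $(1,uwu^{-1})$. Thus, as in Mihailova's construction,
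\begin{equation}\label{E:mih}
z'(1,w)\in\gen F\qquad\mbox{for every }w\in[\Lambda,\Phi].
\end{equation}

Choose $w_*=\prod_i[p_i,p_i']\in\Phi$ with $\bar w_*=aba$. Let $p_{i,n}$ be the words given by lemma~\ref{L:G}(3) for $\bar p_i$, and put $w_n=\prod_i[p_{i,n},p_i']$. Since $\Lambda$ is central modulo $[\Lambda,\Phi]$, we have $w_n\in[\Lambda,\Phi]$ if $n\in I$, and $w_n\in[\Lambda,\Phi]\,w_*$ if $n\in J$.

Let $z_n=z'(1,w_n)$ and $z_*=z'(1,w_*)$, so that $v_*=\varepsilon(w_*)$. By \eqref{E:mih}, $z_n\in\gen F$ if $n\in I$, and $z_n\in\gen F z_*$ if $n\in J$. The product of $F$ is central, so lemma~\ref{L:central}(3) finishes the proof.
\end{proof}

\subsection{The construction on 24 strands}

\begin{prop}\label{P:24}
There exist $N\geqslant1$, cuspidal factorizations $F_I,F_J$, and a computable sequence of cuspidal factorizations $F_n$, all of $\Delta^{2N}\in B_{24}$ and all with $96N$ cusps, such that:
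\begin{enumerate}
\item $F_n\sim F_I$ if $n\in I$, and $F_n\sim F_J$ if $n\in J$.
\item $\gen{F_J}=B_{24}$.
\item Every factor of $F_I$ fixes $(a,b,\ldots,a,b)\in G^{24}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $h\in G$, let $\rho_h$ be the tuple obtained from $(a,b,\ldots,a,b)\in G^{24}$ by replacing each entry $c$ in positions $3,\ldots,8$ with $hch^{-1}$. These six entries have product $1$.

We work in $B_8=\gen{\sigma_1,\ldots,\sigma_7}$, and gather the strands $3,\ldots,8$ into a tube. The centralizer of the full twist of this tube contains two subgroups which commute with each other (compare \cite[section 5]{GW}). One is the group $B_6$ of interior braids. The other is the group of pure tubular braids on three strands, the third strand being the tube, with trivial interior. We shall see that they act on the tuples $\rho_h$ from opposite sides.

By lemma~\ref{L:central}(3), applied to the factorization $(a,b,a,b,a,b)$ of $1\in G$, there are interior braids $\iota_a,\iota_b$ with $\rho_1\cdot\iota_c=\rho_c$ for $c\in\{a,b\}$. The Hurwitz action commutes with conjugation, so $\rho_h\cdot\iota_c=\rho_{hc}$ for every $h$.

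Let $s_1,s_2$ be the standard generators of the tubular braids. If $U$ is the block of entries of the tube, with product $1$, and $c$ is an adjacent entry, then a positive crossing acts by $(c,U)\mapsto(cUc^{-1},c)$ or by $(U,c)\mapsto(c,U)$. Hence the pure braid $s_2^{-1}s_1^2s_2$ sends $\rho_h$ to $\rho_{ah}$, and $s_2^2$ sends $\rho_h$ to $\rho_{bh}$. Let $o_a$ and $o_b$ be the inverses of these two braids.

We extend $\iota$ and $o$ to homomorphisms $\Phi\to B_8$, and put $z(u,v)=o(u)\iota(v)$. This is a homomorphism on $\Phi\times\Phi$, and
$$
\rho_h\cdot z(u,v)=\rho_{\bar u^{-1}h\bar v}.
$$
Let $K$ be the stabilizer of $\rho_1$ in $B_8$, and let $R=\delta_{24}^{12}\in\gen{F_\circ}$. Then $RKR^{-1}\subset\gen{\sigma_{13},\ldots,\sigma_{19}}$ commutes with $K$. So proposition~\ref{P:core} applies with $W=F_\circ$, and gives $Y_0$, $z_n$ and $z_*$.

Conjugation by $aba$ exchanges $a$ and $b$, so the tube of $\rho_1\cdot z_*=\rho_{aba}$ reads $(b,a,b,a,b,a)$. The braid
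$$
\eta=\sigma_3^{-1}\sigma_4^{-1}\sigma_6^{-1}\sigma_7^{-1}
$$
has the same effect on $\rho_1$. Indeed, its first two letters turn $(a,b,a)$ into $(b,a,a^{-1}b^{-1}aba)=(b,a,b)$, and its last two turn $(b,a,b)$ into $(a,b,a)$. Hence $\eta z_*^{-1}\in K$. Let $Y=Y_0\cup\{\eta z_*^{-1}\}$, let $F$ be the concatenation of the $F_\circ^y$ for $y\in Y$, and put
$$
N=2|Y|,\qquad F_n=F\cdot F^{z_n},\qquad F_I=F\cdot F,\qquad F_J=F\cdot F^{z_*}.
$$

Property (1) holds by proposition~\ref{P:core}. Property (3) holds by proposition~\ref{P:F0}(2), since $Y\subset K$. Finally, both $F_\circ$ and $F_\circ^{\eta}$ occur in $F_J$. So $\gen{F_J}$ contains all the $\tau_i$, and also
$$
\eta^{-1}\tau_2\eta=\eta^{-1}\sigma_3^{-1}\sigma_2\sigma_3\eta=\sigma_2 .
$$
By \eqref{E:tau}, a group containing $\tau_i$ contains $\sigma_i$ if and only if it contains $\sigma_{i+1}$. This proves (2).
\end{proof}


\section{Factorizations with full monodromy}\label{S:full}

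We have no reason to believe that $F_J$ is algebraic. The next result will show that some power of it is.

\begin{prop}\label{P:stable}
Let $F$ and $E$ be cuspidal factorizations of $\Delta^{2N}\in B_k$, with the same number $\kappa\geqslant1$ of cusps. If $\gen F=\gen E=B_k$, then $F^{(s)}\sim E^{(s)}$ for some $s\geqslant1$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the monoid of Hurwitz classes of all cuspidal factorizations in $B_k$, under concatenation. By lemma~\ref{L:central}(1), $F$ and $E$ are central in $\mathcal M$. Let $\widehat{\mathcal M}$ be the monoid obtained by inverting $F$. Two factorizations $X,X'$ become equal in $\widehat{\mathcal M}$ if and only if $X\cdot F^{(p)}\sim X'\cdot F^{(p)}$ for some $p\geqslant1$.

We first check that $\widehat{\mathcal M}$ is a group. The factorization $F$ contains a cusp. It also contains a half twist, since otherwise all the exponent sums in $\gen F$ would be multiples of $3$. So every half twist or cusp $t$ is a factor of some $F^h$. By lemma~\ref{L:central}(2) we have $F\cdot F\sim F^h\cdot F$. By cyclic permutations we can move $t$ to either end of $F^h\cdot F$. Hence the class $[t]$ of $t$ is invertible in $\widehat{\mathcal M}$.

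In this group, \eqref{E:move} reads $[t][t'][t]^{-1}=[tt't^{-1}]$. It follows that the $[\sigma_i]$ satisfy the braid relations; for instance, conjugation by $[\sigma_i][\sigma_{i+1}]$ sends $[\sigma_i]$ to $[\sigma_{i+1}]$. So there is a homomorphism $\lambda\colon B_k\to\widehat{\mathcal M}$ with $\lambda(\sigma_i)=[\sigma_i]$, and it satisfies $\lambda(h)[t]\lambda(h)^{-1}=[hth^{-1}]$. In particular $[t]=\lambda(t)$ for every half twist $t$. The element $\zeta=[\sigma_1^3]\lambda(\sigma_1)^{-3}$ commutes with every $[t]$, so it is central. Conjugating, we get $[t]=\zeta\lambda(t)$ for every cusp $t$.

Thus $F$ and $E$ both equal $\zeta^\kappa\lambda(\Delta^{2N})$ in $\widehat{\mathcal M}$. This means that $F^{(p+1)}\sim E\cdot F^{(p)}$ for some $p\geqslant1$. By symmetry, $E^{(q+1)}\sim F\cdot E^{(q)}$ for some $q\geqslant1$. Using the first relation $q$ times and the second one $p$ times, we obtain
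$$
F^{(p+q)}\;\sim\;E^{(q)}\cdot F^{(p)}\;\sim\;E^{(p+q)} .
$$
\end{proof}


\section{Unsolvable problems about plane curves}\label{S:proof}

\begin{proof}[Proof of theorem~\ref{T:main}]
Take $N$, $F_I$, $F_J$ and $F_n$ from proposition~\ref{P:24}, and $E_\circ$ from proposition~\ref{P:E0}. Both $F_J$ and $E_\circ^{(N)}$ are factorizations of $\Delta^{2N}$ with $96N$ cusps and monodromy group $B_{24}$. By proposition~\ref{P:stable} there is $s$ such that $F_J^{(s)}\sim E_\circ^{(m)}$, where $m=sN$. So $F_J^{(s)}$ is algebraic, by lemma~\ref{L:power}. Let $T$ be the sequence of nodes which proposition~\ref{P:cover} associates with it. We put $d=24m$ and
$$
H_n=\Theta_m\big(F_n^{(s)}\cdot T\big),\qquad
H_I=\Theta_m\big(F_I^{(s)}\cdot T\big),\qquad
H_J=\Theta_m\big(F_J^{(s)}\cdot T\big).
$$
The factorizations $F_n^{(s)}$, $F_I^{(s)}$ and $F_J^{(s)}$ have the same product. So $H_n$, $H_I$ and $H_J$ are cuspidal factorizations of $\theta_m^*(\Omega^m)=\Delta^2\in B_d$, with $96m^2=d^2/6$ cusps. One obtains $H_n$ from $H_I$ by conjugating a fixed set of factors by $\theta_m^*(z_n)$, so the sequence $H_n$ is computable.

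Assertion (1) follows from proposition~\ref{P:24}(1) and lemma~\ref{L:lift}(1). By proposition~\ref{P:cover}, $H_J$ is algebraic and $\gen{H_J}=B_d$, which gives (2). Finally, $\varphi$ kills the factors of $T$. So by proposition~\ref{P:24}(3) and lemma~\ref{L:lift}(2), every factor of $H_I$ fixes $(a,b,\ldots,a,b)\in G^d$. The product of this tuple is $(ab)^{12m}=1$. Hence $\pi(H_I)$ maps onto $G$, and therefore onto $Q$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{C:main}]
Consider any of the questions in (1) and (2), for $H=H_n$. If $n\in J$ the answer is yes. If $n\in I$ it is no, because $\pi(H_n)$ is not cyclic. So an algorithm for that question would separate $I$ from $J$.

For (3), recall that there are only finitely many types of algebraic factorizations of $\Delta^2\in B_d$. Indeed, the cuspidal curves of degree $d$ with a given number of cusps, for which a fixed projection is generic, form a constructible set. It has finitely many components, and the type is constant on each of them. Fix one representative of each algebraic type, one of them being $H_J$.

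Suppose that (3) were decidable, and let $H$ be given. If $H$ is not algebraic, it does not have the type of $H_J$. If it is algebraic, we apply to it all sequences of Hurwitz moves and conjugations until one of the representatives appears, which we can detect since the word problem of $B_d$ is solvable. This decides whether $H$ has the type of $H_J$, contradicting (1).
\end{proof}

\begin{remark}\rm
The same search shows that the $H_n$ fall into infinitely many types. Only finitely many of these are algebraic, so we recover the phenomenon discovered in \cite{Mo2}. It also follows from corollary~\ref{C:main} that the number of Hurwitz moves needed to connect two equivalent cuspidal factorizations of $\Delta^2\in B_d$ has no recursive bound in terms of their word lengths.
\end{remark}


\section{Lefschetz fibrations}\label{S:lef}

In this section the periodic braid $\delta_{24}^{12}$ is replaced by the involution of a double covering. We use the following standard fact (see \cite{GS}). If $V\subset\pi_1(\Sigma)$ is the normal subgroup generated by the vanishing cycles of a Lefschetz fibration over a disk, then the total space has fundamental group $\pi_1(\Sigma)/V$. Closing the fibration over $S^2$ kills one more element. This element is central, as it comes from the circle factor of the boundary $\Sigma\times S^1$.

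\begin{lemma}\label{L:inv}
Let $g\geqslant12$. There is a branched double covering $\Sigma\to S$ of a closed surface of genus $4$, with covering involution $R$, such that:
\begin{enumerate}
\item $R$ is a product of right-handed Dehn twists along nonseparating curves which normally generate the kernel $V_0$ of $\pi_1(\Sigma)\to\pi_1(S)$.
\item The complement of some open disk in $S$ lifts to two disjoint copies $\Sigma_0$ and $R(\Sigma_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be a holomorphic line bundle of degree $g-7$ on a Riemann surface $S$ of genus $4$. The bundle $L^2$ has degree at least $10$, so it is very ample. Choose generic sections $f_0,f_1$ of $L^2$. Then they have no common zero, $f_1$ has simple zeros, and $f_0/f_1$ has simple critical points with distinct critical values. Consider the smooth surface
$$
Z=\{(t,p,y)\;:\;t\in\C,\ p\in S,\ y\in L_p,\ y^2=f_0(p)+tf_1(p)\}.
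$$
The function $t$ is a Lefschetz fibration on $Z$. Its regular fibre $\Sigma$ is a double covering of $S$ with $2(g-7)$ branch points, so it has genus $g$. Each vanishing cycle is the preimage of an arc joining two branch points. It is nonseparating because there are further branch points. For large $|t|$, the substitution $y=\sqrt t\,y'$ gives the family $y'^2=f_1+f_0/t$, which is smooth at $t=\infty$. So the monodromy along a large circle is $y\mapsto-y$, that is, $R$.

Over $S\setminus\{f_1=0\}$, the surface $Z$ is the total space of $L$. The fundamental group of this Zariski open set maps onto $\pi_1(Z)$. A small loop around a zero of $f_1$ dies in $Z$, because of the local section $p\mapsto(0,p,\sqrt{f_0(p)})$. Hence $\pi_1(Z)\to\pi_1(S)$ is an isomorphism, which proves (1).

For (2), take a disk containing all the branch points. Outside it, the covering is given by a class in $H^1(S;\Z/2)$. Dragging one branch point around a loop changes this class by the Poincar\'e dual of the loop. So the class vanishes for a suitable choice of the disk.
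\end{proof}

\begin{proof}[Proof of theorem~\ref{T:lefschetz}]
Let $W$ be the concatenation of two copies of the factorization of $R$ in lemma~\ref{L:inv}. It is a factorization of $1$, and $R\in\gen W$.

Take a base point on $\partial\Sigma_0$ and standard generators $\alpha_1,\beta_1,\ldots,\alpha_4,\beta_4$ of $\pi_1(\Sigma_0)$. Let $\Sigma_1\subset\Sigma_0$ be a subsurface of genus two with one boundary component, which carries the last two handles. For $h\in G$ we define $\rho_h\colon\pi_1(\Sigma_0)\to G$ by
$$
\beta_i\mapsto1,\qquad\alpha_1\mapsto a,\qquad\alpha_2\mapsto b,\qquad\alpha_3\mapsto hah^{-1},\qquad\alpha_4\mapsto hbh^{-1}.
$$
The group $\Mod(\Sigma_0)$ acts on homomorphisms on the right, by precomposition. We recall that every automorphism of the free group on the $\alpha_i$ is induced by a mapping class which preserves the normal closure of the $\beta_i$ (see \cite{Gr}). The same holds for $\Sigma_1$.

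Choose $\iota_a,\iota_b$ supported in $\Sigma_1$ which induce the inner automorphisms of $\gen{\alpha_3,\alpha_4}$ given by $\alpha_3$ and $\alpha_4$. Then $\rho_h\cdot\iota_c=\rho_{hc}$ for $c\in\{a,b\}$. Let $o_a,o_b$ be the mapping classes which slide $\Sigma_1$ around $\alpha_1$ and $\alpha_2$. Since $\rho_h$ kills $\partial\Sigma_1$, we have $\rho_h\cdot o_c=\rho_{c^{-1}h}$, for the appropriate direction of sliding. The $o_c$ are supported outside $\Sigma_1$, so they commute with $\iota_a$ and $\iota_b$. As before, we obtain a homomorphism $z(u,v)=o(u)\iota(v)$ such that $z(u,v)$ fixes $\rho_1$ whenever $\bar u=\bar v$.

Let $K$ be the stabilizer of $\rho_1$ in $\Mod(\Sigma_0)$. We regard all these mapping classes as elements of $\Mod(\Sigma)$, extending them by the identity. Then $K$ commutes with $RKR^{-1}$, and proposition~\ref{P:core} gives $Y_0$, $z_n$ and $z_*$. We obtain $Y$ by adding to $Y_0$ the following elements of $K$:
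\begin{enumerate}
\item[(i)] the Dehn twists along $\beta_1,\ldots,\beta_4$;
\item[(ii)] a mapping class which induces the exchange of $(\alpha_1,\alpha_2)$ with $(\alpha_3,\alpha_4)$;
\item[(iii)] for each relator $r_j$ of $G$, a mapping class which induces $\alpha_3\mapsto\alpha_3\,r_j(\alpha_1,\alpha_2)$ and fixes the other $\alpha_i$.
\end{enumerate}
Let $F$ be the concatenation of the $W^y$ for $y\in Y$, and put $F_n=F\cdot F^{z_n}$, $F_I=F\cdot F$ and $F_J=F\cdot F^{z_*}$. Assertion (1) holds by proposition~\ref{P:core}.

The homomorphism $\rho_1$ kills $\partial\Sigma_0$. So it factors through $\pi_1(S)$, and gives a surjection $\pi_1(\Sigma)\to G$ which kills $V_0$. This surjection is invariant under $K$, so it kills all the vanishing cycles of $F_I$. Since $Q$ has trivial centre, $\pi_1(X(F_I))$ maps onto $Q$.

It remains to show that the quotient $\Pi$ of $\pi_1(\Sigma)$ by the vanishing cycles of $F_J$ is trivial. As $W$ occurs in $F_J$, the group $\Pi$ is a quotient of $\pi_1(S)$, so it is generated by $\pi_1(\Sigma_0)$. For each $\gamma\in\pi_1(\Sigma_0)$ there is a loop $\gamma'$, running through $R(\Sigma_0)$ and avoiding the interior of $\Sigma_0$, which has the same image in $\pi_1(S)$. Thus $\gamma\gamma'^{-1}\in V_0$. Suppose that $y\in\Mod(\Sigma_0)$ and that $W^y$ occurs in $F_J$. Then $y^{-1}(V_0)$ also dies in $\Pi$, and $y$ fixes $\gamma'$. Therefore
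$$
y^{-1}(\gamma)=\gamma'=\gamma\qquad\mbox{in }\Pi .
$$
For the elements in (i), these relations kill the $\beta_i$. For (ii), they give $\alpha_1=\alpha_3$ and $\alpha_2=\alpha_4$. For (iii), they give $r_j(\alpha_1,\alpha_2)=1$. So $\Pi$ is a quotient of $G$. Finally, $W^{z_*}$ occurs in $F_J$, and $z_*$ conjugates $\alpha_3$ and $\alpha_4$ by a word representing $aba$. Hence $aba$ is central in $\Pi$. Since conjugation by $aba$ exchanges $a$ and $b$, the group $\Pi$ is cyclic. It is also perfect, so it is trivial.

This proves (2). The last assertion of the theorem follows because $I$ and $J$ are recursively inseparable.
\end{proof}


\begin{thebibliography}{99}

\bibitem{ABKP} J. Amor\'os, F. Bogomolov, L. Katzarkov, T. Pantev, \emph{Symplectic Lefschetz fibrations with arbitrary fundamental groups}, J. Differential Geom. 54 (2000).

\bibitem{Au1} D. Auroux, \emph{Some open questions about symplectic 4-manifolds, singular plane curves and braid group factorizations}, European Congress of Mathematics (Stockholm, 2004), Eur. Math. Soc., 2005.

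\bibitem{Au3} D. Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. 9 (2005).

\bibitem{Au2} D. Auroux, \emph{Mapping class group factorizations and symplectic 4-manifolds: some open problems}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem{ADK} D. Auroux, S. K. Donaldson, L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).

\bibitem{AK} D. Auroux, L. Katzarkov, \emph{Branched coverings of $\CP^2$ and invariants of symplectic 4-manifolds}, Invent. Math. 142 (2000).

\bibitem{BDM} D. Bessis, F. Digne, J. Michel, \emph{Springer theory in braid groups and the Birman--Ko--Lee monoid}, Pacific J. Math. 205 (2002).

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{Ga} F. A. Garside, \emph{The braid group and other groups}, Quart. J. Math. Oxford 20 (1969).

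\bibitem{GS} R. E. Gompf, A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{GW} J. Gonz\'alez-Meneses, B. Wiest, \emph{On the structure of the centralizer of a braid}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004); arXiv:math/0305156.

\bibitem{Gr} H. B. Griffiths, \emph{Automorphisms of a 3-dimensional handlebody}, Abh. Math. Sem. Univ. Hamburg 26 (1964).

\bibitem{Hi} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem{Kaz} I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.

\bibitem{KK} V. Kharlamov, Vik. S. Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. 67 (2003).

\bibitem{Ko} M. Korkmaz, \emph{Lefschetz fibrations and an invariant of finitely presented groups}, Int. Math. Res. Not. (2009).

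\bibitem{LL} S. J. Lee, E. Lee, \emph{Potential weaknesses of the commutator key agreement protocol based on braid groups}, Eurocrypt 2002, Lecture Notes in Comput. Sci. 2332.

\bibitem{LT} E. Liberman, M. Teicher, \emph{The Hurwitz equivalence problem is undecidable}, preprint (2005).

\bibitem{Mak} G. S. Makanin, \emph{On normalizers in the braid group}, Mat. Sb. 86 (1971).

\bibitem{Mar} A. A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR 121 (1958).

\bibitem{Mih} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem{Mil} C. F. Miller III, \emph{The word problem in quotients of a group}, in: Aspects of effective algebra (Clayton, 1979), 1981.

\bibitem{Mo1} B. Moishezon, \emph{Stable branch curves and braid monodromies}, Lecture Notes in Math. 862, Springer, 1981.

\bibitem{Mo2} B. Moishezon, \emph{The arithmetic of braids and a statement of Chisini}, Contemp. Math. 164, Amer. Math. Soc., 1994.

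\bibitem{Oka} M. Oka, \emph{Two transforms of plane curves and their fundamental groups}, J. Math. Sci. Univ. Tokyo 3 (1996).

\bibitem{Sch} P. E. Schupp, \emph{Embeddings into simple groups}, J. London Math. Soc. (2) 13 (1976).

\end{thebibliography}

\end{document}
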